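\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
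\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Limits of klt singularities are Noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for all klt singularities of a fixed dimension, with no assumption on volumes, discrepancies or coefficients. After discarding the functions whose log canonical thresholds tend to zero, every sequence of such singularities has a Noetherian limit with rational singularities. The normalized volume is continuous under this limit, and the dimension drops exactly when the volume tends to zero. Behind this is a structure theorem: in any prescribed range of degrees, a K-semistable log Fano cone coincides with a subalgebra of klt type from a bounded family. As an application, the anti-plurigenera of K-semistable Fano varieties satisfy an ascending chain condition.
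\end{abstract}

\maketitle

\section{Introduction}

Let $x\in(X,\Delta)$ be an $n$-dimensional complex klt singularity with local ring $R$. Its \emph{normalized volume}, introduced by Chi Li \cite{Li18}, is
\[
\hvol(x,X,\Delta)=\min_v A_{X,\Delta}(v)^n\vol(v),
\]
where $v$ runs over the valuations centered at $x$. There is a unique minimizer $v$ with $A_{X,\Delta}(v)=1$, and $\gr_vR$ is the coordinate ring of a K-semistable log Fano cone (see Theorem \ref{thm:sdc}).

The variation of these objects is understood in two situations. In a family over a base of finite type, the normalized volume is lower semicontinuous by Blum and Liu \cite{BL21} and constructible by Xu \cite{Xu20}. When the volume is bounded away from zero and the coefficients lie in a finite set, Xu and Zhuang \cite{XZ24} proved that the cones form a bounded family, extending Jiang's theorem \cite{Jia20} on Fano varieties. The remaining case is that of \emph{collapsing} sequences, whose volumes tend to zero. Such a sequence need not have a Noetherian limit in the $\fm$-adic sense of de Fernex--Musta\c{t}\u{a} \cite{dFM09} and Koll\'ar \cite{Kol08}, because its embedding dimensions can be unbounded.

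We show that a Noetherian limit always exists if the size of a function is measured by its log canonical threshold. Fix a non-principal ultrafilter on $\bN$. All limits in $j$ are taken along it, and $\bK$ denotes the corresponding ultrapower of $\bC$. By convention, $\lct(0)=0$ and units have infinite threshold.

\begin{thm}\label{mainthm}
Let $x_j\in(X_j,\Delta_j)$ be any sequence of $n$-dimensional complex klt singularities, with local rings $R_j$ and minimizers $v_j$. Then
\[
I=\Big\{(f_j)\in\prod_jR_j \;\Big|\; \lim_j\lct_{x_j}(X_j,\Delta_j;f_j)=0\Big\}
\]
is a prime ideal, and $R_\infty=(\prod_jR_j)/I$ has the following properties.
\begin{enumerate}
\item $R_\infty$ is a complete Noetherian local domain with residue field $\bK$ and of dimension at most $n$.
\item $R_\infty$ has a filtration whose associated graded ring is a finitely generated $\bK$-algebra of klt type. Moreover, $R_\infty$ is normal, Cohen--Macaulay and has rational singularities.
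\item There is $C>0$ such that every nonzero $f=(f_j)$ in the maximal ideal $\fm$ of $R_\infty$ satisfies
\[
C^{-1}\le\ord_\fm(f)\cdot\lim_j\lct_{x_j}(X_j,\Delta_j;f_j)\le C.
\]
\item The limit $v_\infty=\lim_jv_j$ is a valuation on $R_\infty$, and
\[
\lim_j\hvol(x_j,X_j,\Delta_j)=\lim_{d\to\infty}\frac{\ell(R_\infty/\fa_d(v_\infty))}{d^n/n!}.
\]
In particular, $\dim R_\infty<n$ if and only if the sequence collapses.
\end{enumerate}
\end{thm}

For example, the fourfold quotient singularities $\frac1j(1,1,-1,-1)$ converge to the threefold ordinary double point. If the theorem of Xu and Zhuang is compared with Cheeger's finiteness theorem, then Theorem \ref{mainthm} plays the role of the theory of collapsed limits \cite{CFG92}.

The statement for cones can be made without ultrafilters. We grade the coordinate ring of a log Fano cone by its Reeb vector, scaled to have log discrepancy $1$. A graded algebra has \emph{size at most $m$} if it has a homogeneous presentation with at most $m$ generators and at most $m$ relations, all of degree at most $m$.

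\begin{thm}\label{thm:cones}
For every $n$ and every function $F\colon\bN\to\bN$ there is an integer $N$ with the following property. If $(\Spec G,\Delta,\xi)$ is an $n$-dimensional K-semistable log Fano cone, then for some $m\le N$ there is a graded subalgebra $H\subset G$ of klt type and of size at most $m$ that contains every homogeneous element of $G$ of degree at most $F(m)$.
\end{thm}

Thus every such cone maps dominantly to a cone of klt type from a bounded family, and the two have the same functions in a range of degrees as long as we like compared with the size of the target. The subalgebra $H$ can have smaller dimension than $G$.

We give two applications. The first concerns the anti-plurigenera $h_V(m)=h^0(V,-mK_V)$ of a $\bQ$-Fano variety $V$.

\begin{cor}\label{cor:acc}
Every sequence of K-semistable $\bQ$-Fano varieties of fixed dimension has a subsequence $V_j$ such that $h_{V_j}$ converges pointwise to the Hilbert function $h_\infty$ of a finitely generated algebra of klt type, and $h_{V_j}\ge h_\infty$ for all $j$. In particular, in each dimension the functions $h_V$ satisfy the ascending chain condition for the lexicographic order.
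\end{cor}

The second is a version of the uniform approximation of volumes by colengths in \cite{BL21} that holds for the minimizers of all klt singularities at once.

\begin{cor}\label{cor:weyl}
For every $n$ and $\epsilon>0$ there is $d_0$ such that every $n$-dimensional klt singularity, with local ring $R$ and minimizer $v$, satisfies
\[
\Big|\frac{\ell(R/\fa_d(v))}{d^n/n!}-\hvol(x,X,\Delta)\Big|\le\epsilon\qquad\text{for all }d\ge d_0.
\]
\end{cor}

The closest earlier results are \cite{XZ24}, which treats the non-collapsed case, and the recent preprint \cite{OAI26} on the Cartier divisor conjecture of Birkar and Shokurov. In our language, the latter implies that $R_\infty\ne\bK$ when the singularities are $\epsilon$-lc for a fixed $\epsilon>0$. We neither use nor reprove these results. Two questions are left open. We do not show that $R_\infty$ itself is of klt type when the singularities are not cones, and we prove nothing about the convergence of minimal log discrepancies.

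We now describe the proof. Stable degeneration reduces Theorem \ref{mainthm} to cones $\Spec G_j$ over log Fano pairs $(S_j,\Delta_{S_j})$. We must show that the sequences of bounded degree form a finitely generated algebra $G_\infty$. K-semistability enters only through a lower bound for the $\alpha$-invariants of the $S_j$, and finite generation fails without such a bound (Example \ref{ex:parabola}). The bound implies that a divisor of very small log discrepancy occurs with very small multiplicity in every $\bQ$-linear system of bounded degree. From this we construct a Mori fiber space on whose fibers all functions of bounded degree are constant. Repeating the construction on the base, we reach varieties $Y_j$ with no small log discrepancies, and these are bounded by Birkar's theorem. The algebra $G_\infty$ is then cut out of a Laurent polynomial ring over the function field of the limit $Y$ by divisorial valuations, all but finitely many of which come from $Y$ in the obvious way. This realizes $G_\infty$ as the ring of functions on an open subset of a variety of Fano type.

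The device of passing from a divisor of small log discrepancy to a fibration comes from the theory of complements \cite{PS09,Bir19}. The use of graded ultraproducts, and the form of Theorem \ref{thm:cones}, are modeled on work on Stillman's conjecture \cite{AnH20,ESS19}. Our description of $G_\infty$ is in the spirit of polyhedral divisors \cite{AH06}.

Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:quot} constructs the bounded varieties $Y_j$. Section \ref{sec:hilb} contains uniform estimates for Hilbert functions of cones, and Section \ref{sec:fg} proves that $G_\infty$ is finitely generated. The results stated above are deduced in Section \ref{sec:proofs}, which ends with examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Varieties are defined over $\bC$ or $\bK$, and boundaries are effective $\bQ$-divisors. We assume $n\ge2$, since the case $n=1$ is immediate. A normal variety $Y$, or its coordinate ring when $Y$ is affine, is of \emph{klt type} if $(Y,\Theta)$ is klt for some $\Theta$. A \emph{log Fano pair} is a projective klt pair $(Y,\Theta)$ with $-(K_Y+\Theta)$ ample, and then $Y$ is of \emph{Fano type}.

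A \emph{divisorial valuation} is a positive rational multiple of some $\ord_E$. Its restriction to a subfield containing $\bC$ is divisorial or trivial. We write $A(E)$ for the log discrepancy $A(\ord_E)$, and a pair is \emph{$\epsilon$-lc} if $A(E)\ge\epsilon$ for all $E$. For a valuation $v$ on a ring we put $\fa_d(v)=\{f\mid v(f)\ge d\}$.

\subsection{Normalized volumes and cones}\label{sec:cones}
A \emph{log Fano cone} $(X,\Delta,\xi)$ consists of a klt pair on $X=\Spec G$, an effective torus action preserving $\Delta$ whose only invariant functions are the constants, and a real cocharacter $\xi$ that is positive on all nonzero weights of $G$. We denote the vertex by $x$. The \emph{degree} of an eigenfunction is the value of $\xi$ on its weight, and $\wt_\xi(f)$ is the lowest degree occurring in $f$. We always scale $\xi$ so that $A_{X,\Delta}(\wt_\xi)=1$. Let $G_{\le d}$ be the span of the eigenfunctions of degree at most $d$, and put
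\[
h(d)=\dim G_{\le d},\qquad \vol(\xi)=\lim_{d\to\infty}n!\,h(d)/d^n .
\]
The cone is \emph{K-semistable} if and only if $\wt_\xi$ minimizes the normalized volume at $x$ \cite{LX18}.

\begin{thm}[\cite{Blu18,LX18,Xu20,XZ21,XZ25}]\label{thm:sdc}
A klt singularity $x\in(X,\Delta)$ with local ring $R$ has a unique minimizer $v$ with $A_{X,\Delta}(v)=1$. The ring $\gr_vR$, graded by $v$, is the coordinate ring of a K-semistable log Fano cone with $\vol(\xi)=\hvol(x,X,\Delta)$.
\end{thm}

We also need Zhuang's uniform version of Li's Izumi inequality.

\begin{thm}[{\cite[Lemma 3.4]{Zhu24}}]\label{thm:izumi}
There is $\alpha>0$, depending only on $n$, such that in the situation of Theorem \ref{thm:sdc} every nonzero $f\in\fm_x$ satisfies
\begin{equation}\label{eq:izumi}
\frac{\alpha}{v(f)}\le\lct_x(X,\Delta;f)\le\frac1{v(f)}.
\end{equation}
\end{thm}

For a rational number $0<\alpha\le1$, we call a log Fano cone an \emph{$\alpha$-cone} if \eqref{eq:izumi} holds for $v=\wt_\xi$. So K-semistable cones are $\alpha$-cones with $\alpha=\alpha(n)$. On an $\alpha$-cone every nonconstant eigenfunction has degree at least $\alpha$, since its threshold is at most $1$. Replacing $\xi$ by a nearby rational vector multiplies all degrees by factors uniformly close to $1$, and so changes $\alpha$ and $\vol(\xi)$ arbitrarily little.

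Suppose that $\xi$ is rational, say $\xi=\xi_0/a$ with $\xi_0$ primitive. In this case \emph{homogeneous} refers to the $\bG_m$-action defined by $\xi_0$. We recall some facts from \cite{Kol04} and \cite[\S3.1, \S9.3]{Kol13}.

Let $S=\Proj G$. The invariant prime divisors $\tilde Q\subset X$ correspond to the prime divisors $Q\subset S$, and $u_Q:=\ord_{\tilde Q}|_{K(S)}$ is a positive integer multiple of $\ord_Q$. Define $\Delta_S$, and $D_f$ for a nonzero homogeneous $f\in G$, by
\begin{equation}\label{eq:uQ}
A_{S,\Delta_S}(u_Q)=A_{X,\Delta}(\tilde Q)\le1,\qquad u_Q(D_f)=\ord_{\tilde Q}(f).
\end{equation}
Then $(S,\Delta_S)$ is a log Fano pair. With $L=-(K_S+\Delta_S)$ we have $D_f\sim_\bQ\deg(f)L$, and every effective $N\sim_\bQ dL$ has a multiple of the form $D_f$. If $(X,\Delta+c\dv f)$ is lc, then so is $(S,\Delta_S+cD_f)$. For an $\alpha$-cone it follows that
\begin{equation}\label{eq:alpha}
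u(N)\le\frac d\alpha\,A_{S,\Delta_S}(u)\quad\text{for all effective }N\sim_\bQ dL\text{ and all divisorial }u.
\end{equation}

Let $\bar X=X\cup S_\infty$ be the projective cone, $\bar\Delta$ the closure of $\Delta$, and $\bar L=aS_\infty$. Then $\bar L$ is ample, and
\begin{equation}\label{eq:projcone}
H^0(\bar X,mS_\infty)=G_{\le m/a},\qquad \bar L^n=\vol(\xi),\qquad -(K_{\bar X}+\bar\Delta)\sim_\bQ(a+1)S_\infty .
\end{equation}

\subsection{Varieties of Fano type}
On a $\bQ$-factorial variety of Fano type one can run a terminating MMP for any divisor, nef $\bQ$-divisors are semiample, pseudo-effective $\bQ$-divisors are $\bQ$-linearly equivalent to effective ones, and section rings are finitely generated \cite{BCHM10}. The Fano type property passes to birational contractions and to bases of contractions \cite[Lemma 2.8]{PS09}. A finite set of exceptional divisors of log discrepancy less than $1$ over a log Fano pair is the set of exceptional divisors of a $\bQ$-factorial model \cite[Corollary 1.4.3]{BCHM10}, and this model is again of Fano type.

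\begin{thm}[{\cite[Theorem 1.1]{Bir21}}]\label{thm:bab}
Fix $n$ and $\epsilon>0$. The projective varieties $Y$ of dimension at most $n$ that have a boundary $\Theta$ with $(Y,\Theta)$ $\epsilon$-lc and $-(K_Y+\Theta)$ nef and big form a bounded family.
\end{thm}

By a \emph{Calabi--Yau structure} on a normal projective variety $Y$ we mean a generalized klt pair $(Y,B+\bM)$ in the sense of \cite{BZ16}, with $B\ge0$ and rational coefficients, such that $K_Y+B+\bM_Y\sim_\bQ0$. The divisor $\bM_Y$ is pseudo-effective. Only finitely many exceptional divisors have log discrepancy at most $1$. A birational contraction carries a Calabi--Yau structure to one with the same log discrepancies. We use the canonical bundle formula in the following form.

\begin{thm}[{\cite[Theorem 1.4]{Fil20}}]\label{thm:cbf}
Let $Y\to Y'$ be a contraction of normal projective varieties, and let $A$ be the log discrepancy function of a Calabi--Yau structure on $Y$. Then
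\[
w'\longmapsto\min\{A(w)\mid w\text{ divisorial},\ w|_{K(Y')}=w'\}
\]
is the log discrepancy function of a Calabi--Yau structure on $Y'$.
\end{thm}

Indeed, the displayed formula is the definition of the discriminant b-divisor, and the cited theorem says that the moduli b-divisor is $\bQ$-Cartier and nef.

\subsection{Ultraproducts}\label{sec:ultra}
A statement holds for \emph{almost all} $j$ if it holds on a member of the ultrafilter. Sequences that agree for almost all $j$ are identified, and we discard the remaining indices without comment.

The field $\bK$ is algebraically closed. If $T$ is of finite type over $\bC$, then $T(\bK)$ is the set of sequences in $T(\bC)$. A point $(t_j)$ lies in a constructible subset of $T$ if and only if almost all $t_j$ do. Hence a sequence of varieties $Y_j$ of bounded degree in a fixed projective space defines a $\bK$-variety $Y$, its \emph{limit}. The prime divisors on $Y$ are the sequences of prime divisors of bounded degree. The rational functions on $Y$ are the sequences of rational functions whose divisors of zeros have bounded degree. See \cite{Sch10} for this formalism.

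\section{Bounded quotients of log Fano pairs}\label{sec:quot}

In this section $(S,\Delta_S)$ is a log Fano pair of dimension at most $n$ that satisfies \eqref{eq:alpha}. We write $A=A_{S,\Delta_S}$ and $L=-(K_S+\Delta_S)$.

A nonzero rational function $\phi$ on $S$ has \emph{height at most $d$} if $\dv(\phi)+N\ge0$ for some effective $N\sim_\bQ dL$. Let $\kappa_d\subset K(S)$ be the field generated by these functions.

\subsection{Quotients}
Call an effective $\bQ$-divisor $N$ \emph{admissible} if $N\sim_\bQ cL$ with $0\le c\le\alpha/2$. The boundary $\Delta_S+N$ and the nef part $(1-c)L$ then form a Calabi--Yau structure on $S$. Its log discrepancy function is $A(u)-u(N)\ge\frac12A(u)$.

\begin{defn}
A \emph{quotient} of $(S,\Delta_S)$ is a $\bQ$-factorial variety $Y$ of Fano type with $K(Y)\subset K(S)$ such that, for every admissible $N$, the formula
\[
A^Y_N(w)=\min\{A(u)-u(N)\mid u\text{ divisorial},\ u|_{K(Y)}=w\}
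\]
defines the log discrepancy function of a Calabi--Yau structure $(Y,B_N+\bM_N)$. We write $A^Y=A^Y_0$. The quotient is \emph{terminal} if $A^Y(E)>1$ for every exceptional divisor $E$ over $Y$.
\end{defn}

A small $\bQ$-factorialization of $S$ is a quotient. A $\bQ$-factorial birational contraction of a quotient is a quotient. By Theorem \ref{thm:cbf}, so is the base of a Mori fiber space whose total space is a quotient. We allow $Y$ to be a point.

\begin{lem}\label{lem:boundary}
Let $Y$ be a quotient, and let $E_1,\dots,E_s$ be prime divisors over $Y$. There is a log Fano pair $(Y,\Theta)$ with $A_{Y,\Theta}\ge\frac12A^Y$ and $A_{Y,\Theta}(E_i)<A^Y(E_i)$ for all $i$. Consequently there is a terminal quotient with function field $K(Y)$.
\end{lem}

\begin{proof}
Choose $u_i$ attaining the minimum that defines $A^Y(E_i)$. Since $L$ is ample, there is an effective $N\sim_\bQ\frac{\alpha}{10}L$ containing the centers of all the $u_i$. Then $A^Y_N(E_i)<A^Y(E_i)$, and $A^Y_N\ge\frac9{10}A^Y$ by \eqref{eq:alpha}.

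Take any log Fano pair $(Y,\Theta_0)$ and a small rational $\delta>0$. Put $B'=(1-\delta)B_N+\delta\Theta_0$ and $\bM'=(1-\delta)\bM_N$. The log discrepancy function $A'$ of $(Y,B'+\bM')$ satisfies $A'(E_i)<A^Y(E_i)$ and $A'\ge\frac45A^Y$. Moreover $H=-(K_Y+B'+\bM'_Y)$ is ample.

Let $p\colon\tilde Y\to Y$ be a log resolution on which $\bM'$ descends, and write $K_{\tilde Y}+\tilde B+\bM'_{\tilde Y}=-p^*H$. Choose a small effective exceptional divisor $F$ with $\frac12p^*H-F$ ample. Choose a general $C\sim_\bQ\bM'_{\tilde Y}+\frac12p^*H-F$ with small coefficients. We may assume that $(\tilde Y,\tilde B+10(F+C))$ is sub-klt. Since $K_{\tilde Y}+\tilde B+F+C\sim_\bQ-\frac12p^*H$, the boundary $\Theta=B'+p_*C$ defines a log Fano pair with $\frac9{10}A'\le A_{Y,\Theta}\le A'$. This proves the first assertion.

Apply it to the finitely many exceptional divisors with $A^Y(E)\le1$. They have $A_{Y,\Theta}(E)<1$, so they can be extracted on a $\bQ$-factorial model of Fano type. Since $A^Y_N\le A^Y$, all the boundaries $B_N$ remain effective on this model. It is a terminal quotient.
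\end{proof}

\subsection{Small log discrepancies produce fibrations}

\begin{lem}\label{lem:mult}
Let $Y$ be a terminal quotient, and let $\phi_1,\dots,\phi_k\in K(Y)$ have height at most $d$. Let $P$ be the sum of their polar divisors on $Y$. Then for every effective $D\sim_\bQ P$ and every prime divisor $E\subset Y$,
\[
\mult_ED\le\frac{2kd}{\alpha}A^Y(E).
\]
\end{lem}

\begin{proof}
Choose effective $N_i\sim_\bQ dL$ with $\dv_S(\phi_i)+N_i\ge0$, and put $N=\sum N_i$. For every divisorial valuation $u$ of $K(S)$ we have
\begin{equation}\label{eq:poles}
\sum_i\max\{0,-u(\phi_i)\}\le u(N).
\end{equation}
Write $D=P+\frac1q\dv_Y(\psi)$ with $\psi\in K(Y)$. We claim that $N'=N+\frac1q\dv_S(\psi)$ is effective.

Let $Q\subset S$ be a prime divisor. If $\ord_Q$ is trivial on $K(Y)$, there is nothing to check. Otherwise it restricts to $m\ord_{E'}$ for an integer $m\ge1$, and $A^Y(E')\le A(Q)/m\le1$. As $Y$ is terminal, $E'$ is a divisor on $Y$. Since $D\ge0$, we get
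\[
-\tfrac1q\ord_Q(\psi)\le m\cdot\mult_{E'}P=\sum_i\max\{0,-\ord_Q(\phi_i)\}\le\mult_QN .
\]
This proves the claim.

Now choose $u$ with $u|_{K(Y)}=\ord_E$ and $A(u)=A^Y(E)$. By \eqref{eq:poles} we have $\mult_EP\le u(N)$. Also $\frac1q\ord_E(\psi)=u(N')-u(N)\le u(N')$. Both $N$ and $N'$ are effective and $\bQ$-linearly equivalent to $kdL$, so \eqref{eq:alpha} gives the bound.
\end{proof}

\begin{prop}\label{prop:descent}
For every positive integer $d$ there is $\epsilon(d)>0$, depending only on $d,n,\alpha$, with the following property. Let $Y$ be a terminal quotient with $\kappa_d\subset K(Y)$, and suppose that $A^Y(E)<\epsilon(d)$ for some prime divisor $E$ over $Y$. Then there is a terminal quotient $Y'$ with $\kappa_d\subset K(Y')$ and $\dim Y'<\dim Y$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:bab} there is an integer $\lambda=\lambda(n)>0$ such that every $\frac12$-lc Fano variety $\Phi$ of dimension $p$, with $1\le p\le n$, has a very ample divisor $H$ with $-K_\Phi\cdot H^{p-1}\le\lambda$. Choose $0<\epsilon=\epsilon(d)<1$ such that
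\[
\frac{1-\epsilon}{\lambda}>\frac{2nd}{\alpha}\,\epsilon .
\]
Let $\phi_1,\dots,\phi_k$ be a transcendence basis of $\kappa_d$ consisting of functions of height at most $d$, so $k\le n$. Let $P$ be as in Lemma \ref{lem:mult}.

We claim that $K_Y+\lambda P$ is not pseudo-effective. As $Y$ is terminal, $E$ lies on $Y$, and $B_0\ge(1-\epsilon)E$. We have
\[
\lambda P-(1-\epsilon)E\sim_\bQ(K_Y+\lambda P)+\big(B_0-(1-\epsilon)E\big)+\bM_{0,Y}.
\]
If the claim failed, this divisor would be pseudo-effective, hence $\bQ$-linearly equivalent to an effective one. We would obtain an effective $D\sim_\bQ P$ with $\mult_ED\ge(1-\epsilon)/\lambda$. This contradicts Lemma \ref{lem:mult} and the choice of $\epsilon$.

The linear system $|P|$ has no fixed component, so a $P$-MMP consists of flips. Its output is again a terminal quotient, and we may therefore assume that $P$ is semiample. The variety $Y$ has terminal singularities, because $A_{Y,0}\ge A^Y$. Choose a general $\Gamma\sim_\bQ\lambda P$ such that $(Y,\Gamma)$ is $\frac12$-lc.

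By the claim, a $(K_Y+\Gamma)$-MMP ends with a Mori fiber space $Y_1\to Y'$. Let $\Gamma_1$ and $P_1$ be the pushforwards of $\Gamma$ and $P$, and let $\Phi$ be a general fiber, of dimension $p$. The pair $(Y_1,\Gamma_1)$ is $\frac12$-lc and the relative Picard number is one, so $\Phi$ is a $\frac12$-lc Fano variety. With $H$ as above,
\[
\lambda\,(P_1|_\Phi\cdot H^{p-1})<-K_\Phi\cdot H^{p-1}\le\lambda .
\]
Since $P_1|_\Phi$ is an effective integral divisor, it is zero. Thus the $\phi_i$ have no poles on the generic fiber, and they belong to $K(Y')$. The field $K(Y')$ is algebraically closed in $K(Y)$, so it contains $\kappa_d$. Finally $Y'$ is a quotient, and we make it terminal by Lemma \ref{lem:boundary}.
\end{proof}

\begin{thm}\label{thm:quotient}
Let $(S_j,\Delta_{S_j})$ be log Fano pairs of dimension at most $n$ that satisfy \eqref{eq:alpha} with a fixed $\alpha$. There are $\epsilon>0$ and terminal quotients $Y_j$, of bounded degree in a fixed projective space, such that:
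\begin{enumerate}
\item $A^{Y_j}(E)\ge\epsilon$ for every prime divisor $E$ over $Y_j$;
\item the degree of $B_N$ is bounded independently of $j$ and of the admissible divisor $N$;
\item every sequence $\phi_j\in K(S_j)$ of bounded height is a rational function on the limit $Y$ of the $Y_j$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider sequences of terminal quotients $Y_j$ of constant dimension such that $\kappa_{d_j}\subset K(Y_j)$ for some integers $d_j\to\infty$. They exist, since we may take $K(Y_j)=K(S_j)$. Choose one of the smallest possible dimension, and put $a_j=\inf_EA^{Y_j}(E)$.

Suppose that $a_j\to0$. Let $d'_j$ be the largest integer $d\le d_j$ with $a_j<\epsilon(d)$. Then $d'_j\to\infty$, and Proposition \ref{prop:descent} gives a sequence of smaller dimension. This contradiction proves (1).

By Lemma \ref{lem:boundary} and Theorem \ref{thm:bab}, the $Y_j$ are bounded. We embed them so that the degrees of $Y_j$ and of $-K_{Y_j}$ are bounded. Since $-K_{Y_j}-B_N$ is pseudo-effective, (2) follows.

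For (3), let $\phi_j$ have height at most $d$. Then $\phi_j\in K(Y_j)$ for almost all $j$. Choose an effective $N\sim_\bQ dL$ with $N'=N+\dv(\phi_j)\ge0$, and put $c=\alpha/(2d)$. The divisor $cN'$ is admissible, and $u(N')\ge u(\phi_j)$ for all $u$. Hence $A^{Y_j}_{cN'}(E)\le1-c\ord_E(\phi_j)$ for every prime divisor $E\subset Y_j$. So $B_{cN'}$ is at least $c$ times the divisor of zeros of $\phi_j$, and (2) bounds the degree of that divisor.
\end{proof}

\section{Uniform estimates for Hilbert functions}\label{sec:hilb}

In this section $(X=\Spec G,\Delta,\xi)$ is an $n$-dimensional $\alpha$-cone.

\begin{lem}\label{lem:upper}
\begin{enumerate}
\item If $p\notin\Supp\Delta$ is a smooth point of $X$ and $0\ne f\in G_{\le d}$, then $\mult_pf\le nd/\alpha$. In particular $h(d)\le(nd/\alpha+1)^n$.
\item For every $\epsilon>0$ there is $d_0=d_0(n,\alpha,\epsilon)$ such that $n!\,h(d)/d^n\le\vol(\xi)+\epsilon$ for all $d\ge d_0$.
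\end{enumerate}
\end{lem}

\begin{proof}
By approximation we may assume that $\xi$ is rational.

(1) Let $f_0$ be the part of $f$ of highest degree, and let $m$ be its $\bG_m$-weight. The functions $f_t(y)=t^mf(t^{-1}\cdot y)$ specialize to $f_0$ at $t=0$. For $c<\alpha/d$, the pair $(X,\Delta+c\dv f_0)$ is klt at the vertex. The points $t\cdot p$ tend to the vertex as $t\to0$. By inversion of adjunction, $(X,\Delta+c\dv f_t)$ is klt at $t\cdot p$ for small $t$. So $(X,\Delta+c\dv f)$ is klt at $p$, and $c\mult_pf<n$. The bound on $h(d)$ follows by taking jets at $p$.

(2) Fix local coordinates at $p$, and let $\nu(f)\in\bN^n$ be the lowest exponent of $f$ for the graded lexicographic order. The Newton--Okounkov body $\Omega$ of $\bar L$ with respect to $\nu$ has volume $\vol(\xi)/n!$ \cite{LM09}. By (1) it lies in the cube $[0,\lceil n/\alpha\rceil]^n$. Moreover
\[
h(d)=\#\nu(G_{\le d}\setminus0)\le\#(d\Omega\cap\bZ^n).
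\]
By \cite[Appendix A]{BL21}, the ratio $\#(d\Omega\cap\bZ^n)/d^n$ converges to the volume of $\Omega$, uniformly over all convex bodies in a fixed cube.
\end{proof}

The next lemma is needed only for the statements about volumes. Its proof adapts the proof of Fujita approximation by Demailly, Ein and Lazarsfeld \cite[\S11.4]{Laz04}.

\begin{lem}\label{lem:fujita}
Suppose that $\xi$ is rational and $\vol(\xi)\ge\epsilon>0$. There is $C=C(n,\alpha,\epsilon)$ such that, for every $d>0$, the space $G_{\le d+C}$ defines a birational map onto a projective variety of degree at least $d^n\vol(\xi)$.
\end{lem}

\begin{proof}
For a log resolution $\mu\colon\tilde X\to\bar X$, put $P_d=\mu^*(\lfloor ad\rfloor S_\infty-K_{\bar X}-\bar\Delta)$. By \eqref{eq:projcone}, $P_d\sim_\bQ d'\mu^*\bar L$ with $d'\ge d$, and
\[
H^0(\tilde X,K_{\tilde X}+\lceil P_d\rceil)\subset G_{\le d}.
\]

Let $p$ be a very general point. Let $\sigma$ be the Seshadri constant of $\bar L$ at $p$, and let $\tau$ be the supremum of the multiplicities at $p$ of effective divisors $\bQ$-linearly equivalent to $\bar L$. Ambro and Ito \cite{AI20} proved that $\bar L^n\le C_n\,\sigma\,\tau^{n-1}$ for a dimensional constant $C_n$. By Lemma \ref{lem:upper}(1) we have $\tau\le n/\alpha$, so $\sigma$ is bounded from below. Fix a bounded $d_1$ with $d_1\sigma>2n$. By Kawamata--Viehweg vanishing, $|K_{\tilde X}+\lceil P_{d_1}\rceil|$ is birational, as in \cite[Proposition 5.1.19]{Laz04}.

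So $G_{\le d_1}$ maps $X$ birationally onto a variety $\bar Z$. The dimension of $G_{\le d_1}$ and the degree of $\bar Z$ are bounded. Hence $\bar Z$ has a resolution $Z$ with a very ample divisor $H\le kH_\infty$, where $k$ is bounded and $H_\infty$ is the pullback of the hyperplane section given by $1\in G_{\le d_1}$. We may assume that $\pi\colon\tilde X\to Z$ is a morphism. Then $\pi^*H\le kd_1\mu^*\bar L$.

Choose a Cartier divisor $N$ on $Z$ with $D=\pi^*N-P_d\ge0$. As $P_d$ is semiample, $\cO_{\tilde X}(-qD)=\fb\cdot\cO_{\tilde X}$ for some $q>0$ and some ideal $\fb$ on $Z$. Thus
\[
\pi_*\cO_{\tilde X}(K_{\tilde X}+\lceil P_d\rceil+(n+1)\pi^*H)=\cO_Z(K_Z+N+(n+1)H)\otimes\cJ(\fb^{1/q}).
\]
This sheaf is globally generated, by Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity. Its sections lie in $G_{\le d+C}$, where $C=(n+1)kd_1$.

By subadditivity, $\fb\subset\cJ(\fb^{1/q})^q$. So on a higher model the divisor cut out by $\cJ(\fb^{1/q})$ is at most $D$, and the moving part of the linear system is at least $P_d+\pi^*(K_Z+(n+1)H)$. Since $K_Z+(n+1)H$ is nef, the moving part has volume at least $P_d^n\ge d^n\vol(\xi)$.
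\end{proof}

\section{Finite generation of the limit}\label{sec:fg}

Let $(X_j=\Spec G_j,\Delta_j,\xi_j)$ be a sequence of $n$-dimensional $\alpha$-cones, with Hilbert functions $h_j$. Define $G_\infty$ to be the $\bK$-algebra of sequences $(f_j)$ such that $f_j\in G_{j,\le d}$ for some $d$ independent of $j$. It is a domain.

By Lemma \ref{lem:upper}(1), the sequences of degree at most $d$ form a $\bK$-vector space of dimension
\begin{equation}\label{eq:growth}
h_\infty(d):=\lim_jh_j(d)\le(nd/\alpha+1)^n .
\end{equation}
In particular every element of $G_\infty$ is a finite sum of homogeneous ones, and $G_\infty$ is graded by the ultrapower of $\bR$.

\begin{thm}\label{thm:fg}
The $\bK$-algebra $G_\infty$ is finitely generated and of klt type.
\end{thm}

\begin{proof}
The algebra does not change when the $\xi_j$ are perturbed slightly. After decreasing $\alpha$, we may therefore assume that they are rational. We use the notation of Section \ref{sec:cones}. Let $Y_j$, $Y$ and $\epsilon$ be given by Theorem \ref{thm:quotient} for the pairs $(S_j,\Delta_{S_j})$.

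\medskip\noindent\textbf{Step 1: homogeneous fractions.}
Inside the ultraproduct of the fields $K(X_j)$, let $\cF$ be the multiplicative group generated by $\bK(Y)^\times$ and the nonzero homogeneous elements of $G_\infty$. Let $\Lambda$ be its group of degrees. If $f,g\in G_j$ are homogeneous of the same degree $d$, then $\dv_{S_j}(f/g)=D_f-D_g$, so $f/g$ has height at most $d$. Theorem \ref{thm:quotient}(3) thus gives an exact sequence
\begin{equation}\label{eq:exact}
1\to\bK(Y)^\times\to\cF\to\Lambda\to0 .
\end{equation}
By \eqref{eq:growth}, the rank $r$ of $\Lambda$ is at most $n$. Fix homogeneous $g_1,\dots,g_r\in G_\infty$ whose degrees form a basis of $\Lambda\otimes\bQ$.

\medskip\noindent\textbf{Step 2: orders of vanishing.}
Let $Q\subset S_j$ be a prime divisor. By \eqref{eq:uQ} and \eqref{eq:alpha}, every nonzero homogeneous $f\in G_j$ satisfies
\begin{equation}\label{eq:ordbound}
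0\le\ord_{\tilde Q}(f)\le\deg(f)/\alpha .
\end{equation}
Suppose that $u_Q$ is nontrivial on $K(Y_j)$, so that it restricts to $m_Q\ord_E$ for an integer $m_Q\ge1$. We then say that $Q$ lies over $E$. Whenever $cD_f$ is admissible, \eqref{eq:uQ} gives
\begin{equation}\label{eq:special}
A^{Y_j}_{cD_f}(E)\le\frac{1-c\ord_{\tilde Q}(f)}{m_Q}.
\end{equation}
The case $c=0$ shows that $E$ is a divisor on $Y_j$ and that $m_Q\le1/\epsilon$.

It follows that a sequence of prime divisors $Q_j\subset S_j$ defines a homomorphism
\[
e\colon\cF\to\bZ,\qquad e(f)=\lim_j\ord_{\tilde Q_j}(f_j).
\]
Let $\cE$ be the set of nonzero homomorphisms of this form. The restriction of $e\in\cE$ to $\bK(Y)^\times$ is either zero, or equal to $m_e\ord_E$ for a prime divisor $E\subset Y$ and an integer $1\le m_e\le1/\epsilon$. In the second case we say that $e$ lies over $E$. The first case includes the possibility that the $Q_j$ lie over divisors of unbounded degree.

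A homogeneous rational function on $X_j$ that is not regular has a pole along some $\tilde Q$. Hence, for $f\in\cF$,
\begin{equation}\label{eq:regular}
f\in G_\infty\iff e(f)\ge0\text{ for all }e\in\cE .
\end{equation}
In particular, if $e(f)=0$ for all $e$, then $f$ is a unit of $G_\infty$, and so $f\in\bK^\times$.

By \eqref{eq:exact}, an element $e\in\cE$ is determined by its restriction to $\bK(Y)^\times$ and by the integers $e(g_i)$. These integers are bounded by \eqref{eq:ordbound}. So only finitely many $e$ vanish on $\bK(Y)^\times$, and only finitely many lie over any given $E$.

\medskip\noindent\textbf{Step 3: a log Fano structure on $Y$.}
For a prime divisor $E\subset Y_j$, let $m_E$ be the largest $m_Q$ with $Q$ over $E$, and let $m_E=1$ if there is no such $Q$. Put $\Gamma_j=\sum_E(1-1/m_E)E$. By \eqref{eq:special} we have $\Gamma_j\le B_0$. So $\Gamma_j$ has bounded degree, and its coefficients lie in a fixed finite set. Let $\Gamma$ be the limit divisor on $Y$. We claim that there is a log Fano pair $(Y,\Theta)$ with $\Theta\ge\Gamma$.

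Lemma \ref{lem:boundary} gives $\frac\epsilon2$-lc log Fano pairs $(Y_j,\Theta_j)$ with $\Theta_j\ge\Gamma_j$. So $-(K_{Y_j}+\Gamma_j)$ is big, and $\Gamma_j$ is dominated by the boundary of an $\frac\epsilon2$-lc Calabi--Yau pair. Run a $-(K_{Y_j}+\Gamma_j)$-MMP. Its output $(Y'_j,\Gamma'_j)$ is $\frac\epsilon2$-lc, and $-(K_{Y'_j}+\Gamma'_j)$ is nef and big. By Theorem \ref{thm:bab} these pairs are log bounded. Their Cartier indices are then bounded \cite[Lemma 2.24]{Bir19}. By effective base point freeness \cite{Kol93}, the system $|-q(K_{Y'_j}+\Gamma'_j)|$ is free for a fixed $q\ge2$.

A general member of this system gives an effective divisor $D_j$ on $Y_j$ such that
\[
D_j\sim-q(K_{Y_j}+\Gamma_j),\qquad (Y_j,\Gamma_j+\tfrac1qD_j)\text{ is klt},\qquad |D_j|\text{ is generically finite}.
\]
The $D_j$ have bounded degree. The displayed conditions are constructible in families, by generic flatness and simultaneous log resolution. So they hold for the limit $(Y,\Gamma,D)$. Write $D\sim_\bQ H+F$ with $H$ ample and $F\ge0$. Then $\Theta=\Gamma+\frac{1-t}{q}D+\frac tqF$ proves the claim for small $t>0$.

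In particular $Y$ is of Fano type, and $\Cl(Y)$ is finitely generated.

\medskip\noindent\textbf{Step 4: finiteness.}
Call a prime divisor $E\subset Y$ \emph{special} if some $e$ over it has $m_e\ge2$ or has $e(g_i)>0$ for some $i$. Apply \eqref{eq:special} to the terms of the sequence $g=g_1\cdots g_r$, with a fixed $c>0$ small enough that the divisors $cD_g$ are admissible. It shows that every special divisor occurs in $B_{cD_g}$ with coefficient at least $\min\{c,\frac12\}$. By Theorem \ref{thm:quotient}(2), there are only finitely many special divisors.

Call $E$ \emph{missing} if no $e$ lies over it. If there were infinitely many missing divisors, a relation among them in $\Cl(Y)$ would give a nonconstant $\phi\in\bK(Y)$ with $e(\phi)=0$ for all $e$. This is impossible by Step 2.

Let $\Sigma$ be the finite set of special or missing divisors. Over each $E\notin\Sigma$ there is exactly one $e_E\in\cE$, and it restricts to $\ord_E$. The remaining elements of $\cE$ form a finite set $\cE_0$.

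Every $f\in\cF$ has a power of the form $\phi\prod g_i^{k_i}$ with $\phi\in\bK(Y)$. So $e_E(f)=0$ for all but finitely many $E$, and we obtain a homomorphism
\[
\cF\to\bZ^{\cE_0}\oplus\bigoplus_{E\notin\Sigma}\bZ
\]
with kernel $\bK^\times$. By \eqref{eq:exact}, $\Lambda$ embeds in the quotient of the target by the image of $\bK(Y)^\times$. This quotient is finitely generated, because $\cE_0$ is finite and $\Cl(Y)$ is finitely generated. Hence $\Lambda\cong\bZ^r$.

\medskip\noindent\textbf{Step 5: conclusion.}
Choose $\chi_1,\dots,\chi_r\in\cF$ lifting a basis of $\Lambda$. Enlarge $\Sigma$, and with it $\cE_0$, so that $e_E(\chi_i)=0$ for all $E\notin\Sigma$ and all $i$. The $\chi_i$ are algebraically independent over $\bK(Y)$, since their degrees are linearly independent. Extend each $e\in\cE$ to a valuation of $\bK(Y)(\chi_1,\dots,\chi_r)$ by
\[
\hat e\Big(\sum_\lambda\phi_\lambda\chi^\lambda\Big)=\min_\lambda e(\phi_\lambda\chi^\lambda).
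\]
By \eqref{eq:exact} and \eqref{eq:regular},
\begin{equation}\label{eq:laurent}
G_\infty=\{f\in\bK(Y)[\chi_1^{\pm1},\dots,\chi_r^{\pm1}]\mid\hat e(f)\ge0\text{ for all }e\in\cE\}.
\end{equation}

Let $W_0=Y\times(\bP^1)^r$, with coordinates $\chi_i$ on the last $r$ factors, and let $\partial$ be the pullback of the toric boundary. For $E\notin\Sigma$, the valuation $\hat e_E$ is the order of vanishing along $E\times(\bP^1)^r$.

Add to $\Theta$ a small multiple of an ample divisor containing all members of $\Sigma$. Then the coefficient $\theta_E$ of $E$ in $\Theta$ satisfies $m_e(1-\theta_E)<1$ whenever $e$ lies over $E\in\Sigma$. For small $\delta>0$, the boundary $\Theta\times(\bP^1)^r+(1-\delta)\partial$ makes $W_0$ a log Fano pair. For $e\in\cE_0$, the valuation $\hat e$ is monomial with integer weights, and its log discrepancy for this pair is
\[
m_e(1-\theta_E)+\delta\sum_i|e(\chi_i)| .
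\]
Here the first term is omitted if $e$ vanishes on $\bK(Y)^\times$. Since $\cE_0$ is finite, we can choose $\delta$ so that all these numbers are less than $1$. Each $\hat e$ with $e\in\cE_0$ is then a positive integer multiple of $\ord_{F_e}$, where $F_e$ is a prime divisor over $W_0$ of log discrepancy less than $1$.

Let $W\to W_0$ be a $\bQ$-factorial model of Fano type that extracts exactly the exceptional $F_e$. Consider the strict transforms on $W$ of the components of $\partial$ and of the divisors $E\times(\bP^1)^r$ with $E\in\Sigma$. Let $Z$ be the sum of those that are not among the $F_e$. Then \eqref{eq:laurent} says that
\[
G_\infty=H^0(W\setminus Z,\cO_W).
\]

The section ring $R(W,Z)=\bigoplus_kH^0(W,kZ)$ is finitely generated. Its $\Proj$ is the ample model of $Z$, which is of Fano type. If $s$ is the canonical section of $Z$, then $G_\infty=R(W,Z)[s^{-1}]_0$ is the coordinate ring of an affine open subset of this ample model. So it is finitely generated and of klt type.
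\end{proof}

We now return from the limit to the cones themselves.

\begin{prop}\label{prop:spread}
There are graded subalgebras $H_j\subset G_j$ of klt type and of bounded size, with homogeneous generators $z_{1,j},\dots,z_{s,j}$, such that:
\begin{enumerate}
\item for every $d$, we have $G_{j,\le d}\subset H_j$ for almost all $j$;
\item a set $\cM$ of monomials in the generators, independent of $j$, is a basis of $G_\infty$ and of almost every $H_j$;
\item $\lim_j\vol(\xi_j)=\lim_{d\to\infty}n!\,h_\infty(d)/d^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $G_\infty=\bK[z_1,\dots,z_s]/J_0$ with homogeneous generators $z_i=(z_{i,j})$ of positive degree. Choose a homogeneous Gr\"obner basis of $J_0$, and let $\cM$ be the set of standard monomials. Representing the coefficients by sequences gives graded algebras $H_j=\bC[z_1,\dots,z_s]/J_{0,j}$ of bounded size and homomorphisms $\psi_j\colon H_j\to G_j$.

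Buchberger's criterion consists of finitely many identities, so $\cM$ is a basis of almost every $H_j$. In particular $\dim H_j=\dim G_\infty$. Spreading out $\Spec G_\infty$ together with a klt boundary shows that almost every $H_j$ is a domain of klt type. A basis of the degree $\le d$ part of $G_\infty$ consists of finitely many polynomials in the $z_i$. So the image of $\psi_j$ contains $G_{j,\le d}$ for almost all $j$.

To obtain (1) and (2), it remains to show that $\psi_j$ is injective. Let $k$ be the dimension of its image $H'_j$. The morphism $X_j\to\Spec H'_j$ is smooth at a general point, and it preserves multiplicities there. By Lemma \ref{lem:upper}(1),
\[
\dim(H'_j\cap G_{j,\le d})\le(nd/\alpha+1)^k .
\]
Hence $h_\infty(d)=O(d^k)$, which gives $k\ge\dim G_\infty=\dim H_j$. Since $H_j$ is a domain, $\psi_j$ is injective.

For (3), we may assume that the $\xi_j$ are rational, by perturbing them by factors that tend to $1$. Given weights $w\in\bR_{>0}^s$, the number of monomials in $\cM$ of weight at most $d$ is $\beta(w)d^n/n!+o(d^n)$. The function $\beta$ is monotone and homogeneous, hence continuous. The degree vectors $w_j$ of the generators converge to some $w\in\bR^s_{\ge\alpha}$, and the right side of (3) equals $\beta(w)$.

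Since $H_j\subset G_j$, we have $\beta(w_j)\le\vol(\xi_j)$. So $\beta(w)\le\lim_j\vol(\xi_j)$, and we are done if this limit is zero. Otherwise, Lemma \ref{lem:fujita} and (1) show that for every $d$ and almost all $j$,
\[
(d+C)^n\beta(w_j)\ge d^n\vol(\xi_j).
\]
Take the limit in $j$, and then let $d\to\infty$.
\end{proof}

\section{Proofs and applications}\label{sec:proofs}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Suppose that the theorem fails for some $n$ and $F$. For each $j$, choose a K-semistable cone for which no $m\le j$ works. By Theorem \ref{thm:izumi}, these are $\alpha$-cones for a fixed $\alpha$. Let $m$ bound the sizes of the subalgebras $H_j$ in Proposition \ref{prop:spread}. For almost all $j$ we have $j\ge m$ and $G_{j,\le F(m)}\subset H_j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By \eqref{eq:izumi}, $I$ is the set of sequences with $\lim_jv_j(f_j)=\infty$. So $I$ is prime, and $v_\infty$ is a real valuation on $R_\infty$. Let $G_j=\gr_{v_j}R_j$. By Theorems \ref{thm:sdc} and \ref{thm:izumi}, the results of Section \ref{sec:fg} apply to these rings.

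For a nonzero $f=(f_j)\in R_\infty$, let $\gamma(f)$ be the class of $(v_j(f_j))$ in the ultrapower of $\bR$. The initial forms of the $f_j$ define an element of $G_\infty$ of degree $\gamma(f)$. Neither depends on the representative of $f$. Thus $\gamma$ is a valuation that refines $v_\infty$, and $\gr_\gamma R_\infty=G_\infty$.

We first check that $R_\infty$ is complete for $v_\infty$. Suppose that $v_\infty(f^{(k+1)}-f^{(k)})>k$ for all $k\ge1$. Let $U_k$ be the set of $j\ge k$ such that $v_j(f_j^{(i+1)}-f_j^{(i)})>i$ for all $i<k$. These sets belong to the ultrafilter, they decrease, and their intersection is empty. Put $f_j=f_j^{(k)}$ for $j\in U_k\setminus U_{k+1}$. Then $v_\infty(f-f^{(k)})\ge k$ for all $k$, so $f^{(k)}\to f$.

By Theorem \ref{thm:fg}, $G_\infty=\bK[z_1,\dots,z_s]/J_0$ with homogeneous generators of degrees $\gamma_i\ge\alpha$. Lift the generators to $R_\infty$. By completeness we get a homomorphism $\bK[[z_1,\dots,z_s]]\to R_\infty$, whose kernel we call $J$. Give $z_i$ the weight $\gamma_i$. Only finitely many monomials have weight below any given real number. By subtracting initial forms repeatedly, we can therefore write every nonzero $f\in R_\infty$ as a power series whose monomials all have weight at least $\gamma(f)$.

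Thus $R_\infty=\bK[[z]]/J$ is a complete Noetherian local domain with residue field $\bK$. The same expression shows that
\[
\alpha\ord_\fm(f)\le v_\infty(f)\le\max_iv_\infty(z_i)\cdot\ord_\fm(f).
\]
Together with \eqref{eq:izumi}, this proves (3). We also have
\[
h_\infty(d-1)\le\ell(R_\infty/\fa_d(v_\infty))\le h_\infty(d).
\]
So $\dim R_\infty=\dim G_\infty\le n$, which completes (1). Part (4) now follows from Proposition \ref{prop:spread}(3).

For (2), let $p_1,\dots,p_l$ be homogeneous generators of $J_0$. For each $k$ there is a power series $q_k$, all of whose monomials have larger weight than $p_k$, such that $p_k-q_k\in J$. The monomials of larger weight than $p_k$ span a finitely generated monomial ideal. Hence, for positive weights on the variables, finitely many linear equations and strict inequalities with integer coefficients suffice to ensure that $p_k$ is the initial form of $p_k-q_k$ for every $k$. This system has the solution $(\gamma_i)$ in an ordered field. So it has a solution $\tau$ in positive integers.

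Let $\fb_\bullet$ be the filtration of $R_\infty$ by $\tau$-weight. Its associated graded ring is a quotient of the domain $G_\infty$ of the same dimension, and so it equals $G_\infty$.

The extended Rees algebra $\mathcal R=\bigoplus_{k\in\bZ}\fb_kt^{-k}$ is of finite type over $R_\infty$, and $\mathcal R/t\mathcal R=G_\infty$. A ring of klt type is normal, Cohen--Macaulay and has rational singularities. For excellent local $\bQ$-algebras, these properties lift from the quotient by a nonzerodivisor; for rational singularities this is Elkik's theorem, in the generality of \cite{Mur25}. So they hold for $\mathcal R$ at its homogeneous maximal ideal. They then hold for its further localization $R_\infty[t^{\pm1}]_{\fm R_\infty[t^{\pm1}]}$, and hence for $R_\infty$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:acc}]
The ring $G_j=\bigoplus_mH^0(V_j,-mK_{V_j})$, graded by $m$, defines a K-semistable log Fano cone whose grading has log discrepancy $1$ \cite{LX20}. Apply Proposition \ref{prop:spread}. The degrees of the generators are bounded integers, so they are constant for almost all $j$. Hence almost all $H_j$ have the same Hilbert function, which we here denote by $h_\infty$. For these $j$ we have $h_{V_j}\ge h_\infty$. Equality holds in any given finite range of degrees for almost all $j$. A diagonal argument gives the subsequence.

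Suppose that the original sequence is strictly increasing for the lexicographic order. Then some term $h_{V_i}$ of the subsequence differs from $h_\infty$. Let $m$ be the first degree in which it does, so that $h_{V_i}(m)>h_\infty(m)$. Some later term agrees with $h_\infty$ up to degree $m$, and it is lexicographically smaller than $h_{V_i}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
The colength of $\fa_d(v)$ lies between $h(d-1)$ and $h(d)$, where $h$ is the Hilbert function of $\gr_vR$. The upper bound follows from Lemma \ref{lem:upper}(2).

If the lower bound failed, there would be K-semistable cones and numbers $d_j\to\infty$ with $\lim_jn!\,h_j(d_j)/d_j^n<\lim_j\vol(\xi_j)$. We use the notation of the proof of Proposition \ref{prop:spread}. For every $\delta>0$ and almost all $j$, the number $h_j(d_j)$ is at least the number of monomials in $\cM$ whose $(1+\delta)w$-weight is at most $d_j$. Hence
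\[
\lim_jn!\,h_j(d_j)/d_j^n\ge\beta(w)=\lim_j\vol(\xi_j),
\]
a contradiction.
\end{proof}

\begin{expl}
For a quotient singularity $\bC^n/\Gamma$, the minimizer is induced by the order of vanishing at the origin. So $R_\infty$ is generated by the sequences of invariants of bounded degree.
\begin{enumerate}
\item For the surfaces $xy=z^j$, the limit is $\bK[[z]]$. The $\fm$-adic limit is the reducible surface $xy=0$.
\item For $\frac1j(1,1)$, the limit is $\bK$. The $\fm$-adic limit has infinite embedding dimension.
\item For $\frac1j(1,1,-1,-1)$, the invariants of degree less than $j$ are those of $\bG_m$ acting with weights $(1,1,-1,-1)$. So the limit is $\bK[[x,y,z,w]]/(xy-zw)$.
\end{enumerate}
\end{expl}

The last example shows that in Theorem \ref{thm:fg} the bound on $\alpha$ cannot be replaced by a bound on the Hilbert functions.

\begin{expl}\label{ex:parabola}
For $j\ge2$, let $V_j$ be the toric log del Pezzo surface whose rays are spanned by $(k,k^2-1)$ with $|k|\le j$. The space $H^0(V_j,-mK_{V_j})$ has a basis indexed by the pairs $(a,b)\in\bZ^2$ such that $bk^2+ak+(m-b)\ge0$ for all integers $|k|\le j$. For fixed $m$, these finite sets decrease with $j$, so the Hilbert functions are uniformly bounded.

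The limit of the anticanonical rings is the semigroup algebra of the integer polynomials of degree at most two that are nonnegative on $\bZ$. It is not finitely generated, because the polynomials $(k-i)(k-i-1)$ with $i\in\bZ$ span infinitely many extremal rays.
\end{expl}

\end{document}
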